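\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[linktocpage=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{TheoC}{Theorem C}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\Sc}{\mathrm{S}}
\newcommand{\Mp}{\mathcal{M}_p}
\newcommand{\V}{\mathcal{L}(\mathrm{G})}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dem}{\noindent {\bf Proof. }}
\newcommand{\fin}{\hspace*{\fill} $\square$ \vskip0.2cm}

\begin{document}

\title[H\"ormander-Mikhlin theory in rank one]{A H\"ormander-Mikhlin theorem without decay \\ for rank one simple Lie groups}
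\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a H\"ormander-Mikhlin theorem on the group von Neumann algebra of every rank one simple Lie group with finite center. Symbols may depend on the length of a group element and on the two endpoints of its geodesic with no decay at infinity. Only the dependence on the rotation around that geodesic is asked to decay, like a power $|1-2/p|+\varepsilon$ of the length, and this exponent is optimal for $SL_2(\R)$. The main tool is an approximate Cotlar identity for groups acting on hyperbolic spaces. It also shows that, for every word hyperbolic group, the completely bounded $L_p$-multipliers are dense among the continuous functions on the Gromov compactification. In an appendix we prove the conjecture of Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate on stratified Lie groups.
\end{abstract}

\maketitle

\addtolength{\parskip}{+1ex}

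\section*{\bf Introduction}

The H\"ormander-Mikhlin theorem on $\R^n$ asks for decay of the derivatives of a symbol, but not of the symbol itself. Its basic examples are the imaginary powers $|\xi|^{it}$ and the smooth functions of the direction $\xi/|\xi|$. The known criteria for simple Lie groups are of a different kind. Let $\V$ be the von Neumann algebra of a unimodular group $\G$ and let $T_m: \lambda(g) \mapsto m(g)\lambda(g)$ be the Fourier multiplier with symbol $m$. Parcet, Ricard and de la Salle \cite{PRS} found a Mikhlin condition for the boundedness of $T_m$ on $L_p(\V)$ when $\G = SL_n(\R)$. Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate \cite{CGPT2} obtained the sharp local theorem for unimodular Lie groups, and a global one for large classes of simple Lie groups. Both global criteria force $m$ to approach a constant like a negative power of $\|\Ad_g\|$, that is, exponentially fast in the distance to the identity. Caspers' theorem for radial symbols \cite{Cas} also assumes exponential decay.

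In higher rank such a loss cannot be avoided for large $p$, by the work of Lafforgue and de la Salle \cite{LdlS}. In rank one, weak amenability \cite{CH} suggests that it is an artifact. Two problems are left open in \cite{CGPT2}, corresponding to the two parts of the Levi decomposition. The first asks for a criterion in rank one which allows arbitrarily slow decay. The second is a conjecture for stratified groups. We solve both. The first cannot be reduced to Schur multipliers by Fourier-Schur transference, which was recently shown to fail for free groups and for $PSL_2(\R)$ \cite{GPPW}.

Let $\G$ be a connected simple Lie group of real rank one, with finite center and dimension $n$. Let $\X = \G/\K$ be its symmetric space, with base point $o$, and set $r(g) = d(o,go)$. Every $g \notin \K$ has a polar decomposition $g = k_1 a_r k_2$ with $r = r(g)$. It is unique up to replacing $(k_1,k_2)$ by $(k_1u,u^{-1}k_2)$, with $u$ in the centralizer $\M$ of $\{a_r\}$ in $\K$. The cosets $k_1\M$ and $\M k_2$ give the directions of $go$ and $g^{-1}o$. The remaining variable in $\M$ is a rotation around the geodesic, and we average it out by setting
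$$m^\flat(k_1 a_r k_2) = \int_\M m(k_1 u a_r k_2) \, du.$$
Write $d^\gamma$ for left-invariant Lie derivatives and $L_{\mathrm R}$ for the Riemannian distance to the identity in $\G$. The Mikhlin norms near the identity and at infinity are
\begin{align*}
\|m\|_{\mathrm{loc}} &= \sum_{|\gamma| \le [\frac n2]+1} \, \sup_{r(g) \le 2} L_{\mathrm R}(g)^{|\gamma|} \big| d_g^\gamma m(g) \big|, \\
\|m\|_{J,\sigma} &= \sum_{|\alpha|+|\beta|+j \le J} \, \sup_{\substack{r \ge 1 \\ k_1,k_2 \in \K}} r^\sigma \big| d_{k_1}^\alpha d_{k_2}^\beta (r \partial_r)^j m(k_1a_rk_2) \big|.
\end{align*}

\begin{TheoA}[HM in rank one]
There is an integer $J$, depending only on $\G$, such that for all $1<p<\infty$ and $\sigma > |1-\frac2p|$
$$\big\| T_m: L_p(\V) \to L_p(\V) \big\|_{\mathrm{cb}} \le C_{p,\sigma} \Big( \|m\|_{\mathrm{loc}} + \|m\|_{J,0} + \|m - m^\flat\|_{J,\sigma} \Big).$$
If $\G = SL_2(\R)$, this inequality fails for every $\sigma < |1-\frac2p|$.
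\end{TheoA}

The norm $\|m\|_{J,0}$ is the Euclidean Mikhlin condition written in polar coordinates. A few comments are in order.
\begin{itemize}
\item[i)] No decay is required when $m = m^\flat$. This covers the imaginary powers of the length, the smooth functions of the two directions, and radial symbols tending to $0$ as slowly as we wish. For $PSL_2(\R)$ the group $\M$ is trivial and the last term is absent. The groups $Sp(k,1)$ and $F_{4(-20)}$, which have property (T), are included.
\item[ii)] The last term has no Euclidean counterpart. On $SL_2(\R)$, even symbols need no decay while odd ones do. The decay is logarithmic in $\|\Ad_g\|$.
\item[iii)] The theorem is specific to rank one. It bounds uniformly the smooth cutoffs of $\log\|\Ad_g\|$ at all scales. In higher rank these are not uniformly bounded for large $p$ \cite{LdlS,dL}.
\end{itemize}
The local regularity order is the sharp one from \cite{CGPT2}. We have not optimized $J$.

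The main difficulty lies in the symbols which depend on the direction. For free groups, the model is the theorem of Mei and Ricard \cite{MR} on functions of the first letter, extended in \cite{MRX}. It rests on a Cotlar identity. Related identities hold for groups acting on tree-like structures and certain buildings \cite{GPX,LX}, and a Hilbert transform on $SL_2(\R)$ has been induced from a lattice in \cite{WXY}. Mei \cite{Mei} has studied Cotlar properties and unconditional Fourier decompositions for groups acting on hyperbolic spaces; our argument is independent of that work. We treat symbols which extend continuously to the boundary, which may be connected. Let $\overline{\X}$ be the closed ball obtained by adding to $\X$ its sphere at infinity.

\begin{TheoB}[Boundary multipliers]
Let $1<p<\infty$.
\begin{itemize}
\item[i)] Let $\Gamma$ be a closed unimodular subgroup of $\G$, such as $\G$ itself or any discrete subgroup. If $m(g) = u(go)$ with $u: \overline{\X} \to \C$, then
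$$\big\| T_m: L_p(\mathcal L(\Gamma)) \to L_p(\mathcal L(\Gamma)) \big\|_{\mathrm{cb}} \le C_p \|u\|_{C^{[\frac12 \dim \X]+1}(\overline{\X})}.$$
\item[ii)] Let $\Gamma$ be a word hyperbolic group. The functions in $C(\Gamma \cup \partial\Gamma)$ which are completely bounded multipliers on $L_q(\mathcal L(\Gamma))$ for all $1<q<\infty$ form a dense subalgebra. Given disjoint closed sets $E_0, E_1 \subset \Gamma \cup \partial \Gamma$, there is such a multiplier equal to $0$ on $E_0$ and to $1$ on $E_1$.
\end{itemize}
\end{TheoB}

For these symbols the Cotlar identity has an error. It is a bilinear multiplier whose symbol decays like $e^{-\varepsilon|gh|}$, too slowly to be summed against the volume growth. The key observation is that its piece at $|gh| \approx s$ is exponentially small in $s$ as a map $L_2 \times L_2 \to L_1$, and only polynomially large as a map $L_\infty \times L_\infty \to L_\infty$. Both endpoints are estimates for Schur multipliers on bounded operators, where amenability plays no role. Interpolation then gives a summable bound for every finite $p$.

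Our last result is the conjecture in the Appendix of \cite{CGPT2}. Let $\G$ be a stratified group and fix a basis of its Lie algebra made of homogeneous vectors, with weights $\ell_1, \ldots, \ell_n$. Set $\{\gamma\} = \sum_i \ell_{j_i}$ for $\gamma = (j_1, \ldots, j_{|\gamma|})$ and let $L_{\mathrm{SR}}$ be the subRiemannian length.

\begin{TheoC}[HM for stratified groups]
If $\G$ is a stratified Lie group of dimension $n$ and $1<p<\infty$, then
$$\big\| T_m: L_p(\V) \to L_p(\V) \big\|_{\mathrm{cb}} \lesssim \frac{p^2}{p-1} \sum_{|\gamma| \le [\frac n2]+1} \big\| L_{\mathrm{SR}}(g)^{\{\gamma\}} d_g^\gamma m(g) \big\|_\infty.$$
\end{TheoC}

Section \ref{S1} contains the approximate Cotlar identity. Sections \ref{S2} and \ref{S3} apply it to hyperbolic groups and to Lie groups, which proves Theorem B. Section \ref{S4} develops the Littlewood-Paley theory needed for the radial variable, and Section \ref{S5} proves Theorem A. The proof of Theorem C is independent and is given in the Appendix.

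\section{\bf An approximate Cotlar identity} \label{S1}

\subsection{Kernels and bilinear multipliers}

Let $\G$ be a second countable unimodular group. We write $L_p$ for $L_p(M_d \otimes \V)$, with trace $\tau$. All constants will be independent of $d$, and $\|m\|_{\Mp}$ stands for the cb-norm of $T_m$ on $L_p(\V)$. The elements $x = \int \widehat x(g) \otimes \lambda(g) \, dg$ with $\widehat x$ continuous and compactly supported form a $*$-algebra $\mathcal A$, which is dense in $L_p$ for $2 \le p < \infty$. If $m^*(g) = \overline{m(g^{-1})}$, then $(T_mx)^* = T_{m^*}(x^*)$. This and duality give
\begin{equation} \label{Eq-Dual}
\|m^*\|_{\Mp} = \|m\|_{\Mp} = \|\overline m\|_{\mathcal M_{p'}}.
\end{equation}

We represent $x \in L_2 \cap L_\infty$ on $L_2(\G;\C^d)$ by the kernel $x(P,Q) = \widehat x(P^{-1}Q)$, with $P,Q \in \G$. The Schur norm $\|\Phi\|_\Sc$ of a scalar kernel is the infimum of $\sup \|\xi\| \sup\|\eta\|$ over the factorizations $\Phi(P,Q) = \langle \xi(P), \eta(Q) \rangle$ by Borel maps into a separable Hilbert space. It is submultiplicative. Multiplying the kernel of an operator by $\Phi$ increases its norm at most by the factor $\|\Phi\|_\Sc$. We shall often use
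\begin{equation} \label{Eq-Sum}
\Big\| \sum_j \alpha_j(P) \beta_j(Q) \Phi_j(P,Q) \Big\|_\Sc \le \sup_P \|\alpha(P)\|_{\ell_2} \sup_Q \|\beta(Q)\|_{\ell_2} \sup_j \|\Phi_j\|_\Sc,
\end{equation}
and its analogue for integrals. For a symbol $m$, we write $\|m\|_\Sc$ for the Schur norm of $m(P^{-1}Q)$. It bounds the cb-norm of $T_m$ on $L_1$ and on $L_\infty$, so that
\begin{equation} \label{Eq-Interp}
\|m\|_{\Mp} \le \|m\|_\Sc^{|1-2/p|} \|m\|_\infty^{1-|1-2/p|}.
\end{equation}
The bilinear multiplier with bounded symbol $\sigma: \G \times \G \to \C$ is
$$B_\sigma(x,y) = \iint \sigma(g,h) \, \widehat x(g) \widehat y(h) \otimes \lambda(gh) \, dg \, dh.$$
If $\sigma(g,h)$ vanishes for $gh$ outside a compact set and $x,y \in L_2$, then $B_\sigma(x,y)$ has bounded and compactly supported coefficients. In particular it lies in $L_2 \cap L_\infty$.

\begin{lemma} \label{Lem-L1}
For such $\sigma$ we have $\|B_\sigma(x,y)\|_1 \le \| ( \sigma(P^{-1},R) )_{P,R} \|_\Sc \, \|x\|_2 \|y\|_2$.
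\end{lemma}

\dem Given $z \in L_2 \cap L_\infty$, the change of variables $(g,h) = (P^{-1},R)$ gives
$$\tau \big( B_\sigma(x,y) z \big) = \iint \sigma(P^{-1},R) \, \mathrm{tr} \big( \widehat y(R) \, z(R,P) \, \widehat x(P^{-1}) \big) \, dP \, dR.$$
This is a matrix coefficient of the operator with kernel $\sigma(P^{-1},R) z(R,P)$, at two vectors of norms $\|x\|_2$ and $\|y\|_2$. Take the supremum over $\|z\|_\infty \le 1$. \fin

\subsection{Symbols which are regular at infinity}

Let $\X$ be a proper geodesic space with Gromov product $(x|x')_c = \frac12 ( d(x,c) + d(x',c) - d(x,x') )$. We assume that triangles are $\delta$-thin: geodesics from $c$ to $x$ and to $x'$ stay within distance $\delta$ up to time $(x|x')_c$. We also assume bounded geometry: the cardinality of a $1$-separated subset of a ball is bounded in terms of the radius. Let $\G$ act on $\X$ continuously, properly and isometrically. Fix $o \in \X$, identify $P$ with $Po$ in metric expressions and set $|P| = d(o,P)$. We suppose that for $s = 1,2,4,\ldots$ there are continuous functions $\chi_s$ on $\G$ with
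\begin{equation} \tag{W} \label{Eq-W}
\chi_s(g) = 1 \ \mbox{ if } |g| \le s, \qquad \chi_s(g) = 0 \ \mbox{ if } |g| \ge Cs, \qquad \|\chi_s\|_\Sc \le Cs^2.
\end{equation}
A bounded continuous symbol $m$ is \emph{regular at infinity}, with constants $\varepsilon>0$ and $(A_D)_{D>0}$, when the following holds. If $c \in \X$ and $U,V \subset \G$ are Borel sets with $(P|Q)_c \le D$ on $U \times V$, there is a function $\alpha$ on $U$ such that
\begin{equation} \label{Eq-Reg}
\Big\| e^{\varepsilon d(P,c)} \big( m(P^{-1}Q) - \alpha(P) \big) \Big\|_{\Sc(U \times V)} \le A_D.
\end{equation}

\begin{theorem} \label{Thm-Cotlar}
There is $D$, depending only on $\X$, such that every symbol which is regular at infinity satisfies $\|m\|_{\Mp} \lesssim \|m\|_\infty + A_D$ for $1<p<\infty$. The constant depends only on $p$, $\varepsilon$, $\X$ and the constant in \eqref{Eq-W}.
\end{theorem}

\dem With $D$ as chosen below, normalize $\|m\|_\infty + A_D = 1$. We divide the argument into four steps.

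\noindent \textbf{1) A Whitney decomposition.} For each integer $j \ge 0$, fix a maximal $1$-separated subset of the sphere of radius $j$ around $o$. If $|P| \ge j$, let $z_j(P)$ be the first point of this finite set lying within distance $1$ of the point at time $j$ of some geodesic from $o$ to $P$. If $|P|<j$ put $z_j(P) = \emptyset$. These maps are Borel. Define
$$\mathcal N_j = \big\{ (P,Q): |P|,|Q| \ge j, \ d(z_j(P),z_j(Q)) \le \delta+2 \big\}, \qquad W_j = \1_{\mathcal N_j} - \1_{\mathcal N_{j+1}}.$$
Then $\sum_{j \ge 0} W_j = 1$. A pair belongs to $\mathcal N_j$ when $(P|Q)_o \ge j$, and every pair in $\mathcal N_j$ has $(P|Q)_o \ge j - \delta/2 - 2$. Therefore $W_j(P,Q) \neq 0$ implies
\begin{equation} \label{Eq-Tripod}
|P|,|Q| \ge j, \qquad d(P,Q) = (|P|-j) + (|Q|-j) + O(1),
\end{equation}
and $d(z_j(P),z_j(Q)) = O(1)$. Partition $\{|P| \ge j\}$ into cells according to the value of $(z_j,z_{j+1})$. Then $W_j$ is a sum of terms $\pm \1_{U \times V}$ with $U,V$ cells. By bounded geometry, each cell occurs a bounded number of times. Given such a term, let $c$ be the value of $z_j$ on $U$. For $P \in U$ and $Q \in V$ we have $d(P,c) = |P|-j+O(1)$ and $d(Q,c) = |Q|-j+O(1)$. Hence $(P|Q)_c$, $(P|e)_c$ and $(Q|e)_c$ are bounded by a constant $D$ which depends only on $\X$.

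Set $\Delta(P,Q) = m(P^{-1}) - m(P^{-1}Q)$. Apply \eqref{Eq-Reg} on $U \times (V \cup \{e\})$ and subtract the column $Q = e$, which eliminates $\alpha$. Do the same with $U$ and $V$ interchanged. Adding over the rectangles by \eqref{Eq-Sum}, we obtain
\begin{align}
W_j(P,Q) \Delta(P,Q) &= e^{-\varepsilon(|P|-j)} \Phi_j(P,Q), \label{Eq-Phi} \\
W_j(P,R) \Delta(P,R) \overline{\Delta(R,P)} &= e^{-\varepsilon(|P|-j)} e^{-\varepsilon(|R|-j)} \Psi_j(P,R). \label{Eq-Psi}
\end{align}
Here $\Phi_j$ and $\Psi_j$ are supported where $W_j \neq 0$, and $\|\Phi_j\|_\Sc + \|\Psi_j\|_\Sc \lesssim 1$.

\noindent \textbf{2) Exponential gain in $L_1$.} Let
$$\sigma(g,h) = \big( m(g) - m(gh) \big) \big( m^*(h) - m^*(gh) \big).$$
Write $\sigma = \sum_s \sigma_s$ over $s = 1,2,4,\ldots$, where $\sigma_s(g,h) = \sigma(g,h)\omega_s(gh)$, $\omega_1 = \chi_1$ and $\omega_s = \chi_s - \chi_{s/2}$. Note that $\sigma(P^{-1},R) = \Delta(P,R)\overline{\Delta(R,P)}$ is the sum over $j$ of the kernels \eqref{Eq-Psi}. If $\omega_s(P^{-1}R) W_j(P,R) \neq 0$, then \eqref{Eq-Tripod} shows that $|P|-j \ge s/4 - C$ or $|R|-j \ge s/4-C$. We may thus multiply the $j$-th term by $\1_{|P|-j \ge s/4-C} + \1_{|P|-j < s/4-C}\1_{|R|-j \ge s/4-C}$. Now \eqref{Eq-Sum}, \eqref{Eq-W} and Lemma \ref{Lem-L1} give
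\begin{equation} \label{Eq-End1}
\|B_{\sigma_s}(x,y)\|_1 \lesssim s^2 e^{-\varepsilon s/4} \|x\|_2 \|y\|_2.
\end{equation}

\noindent \textbf{3) Polynomial loss in $L_\infty$.} Let $x,y \in L_2 \cap L_\infty$. The kernel of $w = B_{\sigma_s}(x,y)$ at $(P,R)$ is $\omega_s(P^{-1}R)$ times
$$\int_\G \big( m(P^{-1}Q) - m(P^{-1}R) \big) \overline{\big( m(R^{-1}Q) - m(R^{-1}P) \big)} \, x(P,Q) y(Q,R) \, dQ.$$
It vanishes unless $||P|-|R|| \le Cs$. So $w$ is block tridiagonal with respect to shells of width $Cs$, and $\|w\|_\infty \le 3 \sup_\Sigma \|\1_\Sigma w \1_\Sigma\|$ over the shells $\Sigma = \{t \le |P| \le t+2Cs\}$. For $P \in \Sigma$ and arbitrary $Q$, identity \eqref{Eq-Phi} gives
$$m(P^{-1}Q) = m(P^{-1}) - \sum_{0 \le j \le t+2Cs} e^{-\varepsilon(|P|-j)} \Phi_j(P,Q).$$
The $j$-th term has Schur norm $\lesssim \min(1, e^{-\varepsilon(t-j)})$. Hence $\|m(P^{-1}Q)\|_{\Sc(\Sigma \times \G)} \lesssim s$, uniformly in $t$. Expand the integrand in four terms. Each of them arises from $\1_\Sigma x$ and $y \1_\Sigma$ by taking the product and applying two such Schur multipliers, to the factors or to the product. Together with \eqref{Eq-W}, this yields
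\begin{equation} \label{Eq-End2}
\|B_{\sigma_s}(x,y)\|_\infty \lesssim s^4 \|x\|_\infty \|y\|_\infty.
\end{equation}

\noindent \textbf{4) Conclusion.} Bilinear interpolation \cite[Theorem 4.4.1]{BL} between \eqref{Eq-End1} and \eqref{Eq-End2} bounds $B_{\sigma_s}: L_{2p} \times L_{2p} \to L_p$ by $Cs^4e^{-\varepsilon s/4p}$. This is summable in $s$, so
$$\|B_\sigma(x,y)\|_p \le E_p \|x\|_{2p}\|y\|_{2p} \quad \mbox{for } x,y \in \mathcal A \mbox{ and } 1 \le p<\infty.$$
Let $x \in \mathcal A$ and $u = T_mx$. Expanding $\sigma$, we find
$$uu^* = T_{m^*}(ux^*) + T_m(xu^*) - T_mT_{m^*}(xx^*) + B_\sigma(x,x^*).$$
If $C_p = \|m\|_{\Mp}$ is finite, then \eqref{Eq-Dual} gives
$$\|u\|_{2p}^2 \le 2C_p \|u\|_{2p}\|x\|_{2p} + (C_p^2+E_p) \|x\|_{2p}^2.$$
Thus $C_{2p} \le C_p + (2C_p^2+E_p)^{1/2}$. Since $C_2 \le 1$, induction and interpolation cover $2 \le p<\infty$. The symbol $\overline m$ is also regular at infinity, so \eqref{Eq-Dual} covers $1<p<2$. \fin

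\section{\bf Hyperbolic groups} \label{S2}

The symbols below come from a random walk towards a base point. It is a variant of the averaging process of Mineyev \cite{Mi} and of Alvarez and Lafforgue \cite{AL}. What we need is that it both contracts and has finite memory.

\noindent {\bf Proof of Theorem B ii).} Let $\X$ be a Cayley graph of $\Gamma$, with $\delta$ a positive integer, and put $\ell = 4\delta$. Ozawa \cite[Theorem 1]{Oz} proved that the indicator of the sphere of radius $j$ has Schur norm $O(j+1)$. Hence \eqref{Eq-W} holds with indicators of balls. Given $P \neq y$ in $\Gamma$, let $t$ be the largest multiple of $\ell$ smaller than $d(P,y)$ and set
$$\Pi_P(y) = \big\{ x \in \Gamma: d(P,x) = t, \ d(x,y) \le d(P,y) - t + \delta \big\}.$$
The \emph{$P$-chain} jumps from $y$ to a uniformly distributed point of $\Pi_P(y)$. This construction commutes with left translations.

\noindent \textbf{1) Contraction.} Take $P = e$ and let $\gamma_y$ be any geodesic from $e$ to $y$. If $x \in \Pi_e(y)$ then $(x|y)_e \ge t-\delta/2$, so $d(x,\gamma_y(t)) \le 2\delta$. It follows that the chain started at $g$ visits each sphere $S_t$, with $t \in \ell\Z$ and $0 \le t \le |g|$, within distance $3\delta$ of $\gamma_g(t)$. Indeed, if $y \in S_{t+\ell}$ is within $3\delta$ of $\gamma_g(t+\ell)$, thinness gives $d(\gamma_y(t),\gamma_g(t)) \le \delta$.

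Consequently, the chains started at $g$ and $g'$ are within $7\delta$ of each other on all these spheres with $t \le (g|g')_e$. If $y,y' \in S_{t+\ell}$ and $d(y,y') \le 7\delta$, then $(y|y')_e \ge t$ and $\gamma_y(t) \in \Pi_e(y) \cap \Pi_e(y')$. These sets have bounded size. So the two chains can be coupled to merge, at each such step, with probability bounded below.

Fix $F \in C(\Gamma \cup \partial\Gamma)$ and a positive multiple $t_0$ of $\ell$. If $|g| \ge t_0$, let $m(g)$ be the expectation of $F$ at the point where the $e$-chain started at $g$ visits $S_{t_0}$. If $|g|<t_0$, put $m(g) = F(g)$. The coupling gives $\varepsilon>0$ such that
\begin{equation} \label{Eq-Holder}
|m(g)-m(g')| \le C_{F,t_0} \, e^{-\varepsilon(g|g')_e}.
\end{equation}
Thus $m$ extends continuously to $\Gamma \cup \partial\Gamma$. For $|g| \ge t_0$, the value $m(g)$ is an average of values $F(x)$ with $(x|g)_e \ge t_0-2\delta$. Therefore $m \to F$ uniformly as $t_0 \to \infty$. Moreover, if $F = i$ on a neighborhood of $E_i$ for $i = 0,1$, then $m = i$ on $E_i$ for large $t_0$. By Theorem \ref{Thm-Cotlar}, it only remains to show that $m$ is regular at infinity.

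\noindent \textbf{2) Finite memory.} Moving $c$ to a vertex and translating, we may take $c = e$ in \eqref{Eq-Reg}. Let $(P|Q)_e \le D$ on $U \times V$. By thinness, a geodesic $[P,Q]$ has a point $e'$ with $d(e,e') \le D+\delta$ and $d(P,e') \le |P|$. Every point $y'$ of this geodesic beyond $e'$ satisfies $(P|y')_e \le D+\delta$.

Let $t_P$ be the least multiple of $\ell$ with $t_P \ge |P|+t_0$. Start the $P$-chain at $Q$ and stop it as soon as its distance to $P$ is at most $t_P$. The stopping point $x$ has $(P|x)_e \le D+4\delta$, so $|x| \le t_0+\ell+2D+8\delta$. It therefore lies in a fixed finite ball $B$. If $\pi_{P,Q}$ denotes its law, the Markov property gives
\begin{equation} \label{Eq-Markov}
m(P^{-1}Q) - m(P^{-1}) = \sum_{x \in B} \pi_{P,Q}(x) \big( m(P^{-1}x) - m(P^{-1}) \big).
\end{equation}
Let $B'$ be the ball of radius $D+10\delta+1$ around $e$. The \emph{type} of $P$ is the restriction of $d(P,\cdot)-|P|$ to $B'$, together with $|P|$ modulo $\ell$. There are finitely many types. Let $y$ be a possible position of the chain before it stops, and let $d(x,y) \le \ell+\delta$. Then $(P|x)_e \le D+9\delta$, so a geodesic from $P$ to $x$ meets $B'$ and
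$$d(P,x) - |P| = \min_{z \in B'} \big( d(P,z) - |P| + d(z,x) \big).$$
This formula also holds for $x = Q$. Hence the type of $P$ determines $\Pi_P(y)$ and the stopping rule. By induction on the number of steps, $\pi_{P,Q} = \pi_{P',Q}$ whenever $Q \in V$ and $P,P' \in U$ have the same type.

So \eqref{Eq-Markov} is a sum of boundedly many products of a function of $P$ and a function of $Q$, indexed by the types and by $B$. The functions of $Q$ are bounded by $1$. Those of $P$ are $O(e^{-\varepsilon|P|})$ by \eqref{Eq-Holder}, since $(x|e)_P \ge |P|-|x|$. This proves \eqref{Eq-Reg}. \fin

\section{\bf Rank one simple Lie groups} \label{S3}

Let $\G$ be as in Theorem A. We refer to \cite{Kn} for the structure theory. Normalize $a_r$ so that $\Ad(a_r)$ acts on the root space $\mathfrak g_\beta$ as $e^{\beta r}$, where $\beta \in \{0,\pm1,\pm2\}$ and $\mathfrak g_1 \neq 0$. Let $\kappa \in \{1,2\}$ be the largest root. Scale the metric of $\X$ so that $r \mapsto a_ro$ has unit speed. Put $\N = \exp(\mathfrak g_1 \oplus \mathfrak g_2)$, with dilations $\delta_tv = a_{\log t} v a_{-\log t}$. Let $\overline\N$ be the opposite group and take $w \in \K$ with $wa_rw^{-1} = a_{-r}$. Every $v \in \N \setminus \{e\}$ has a Bruhat decomposition
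\begin{equation} \label{Eq-Bruhat}
vw = \overline v \, u \, a_s \, v', \qquad \overline v \in \overline\N, \ u \in \M, \ s \in \R, \ v' \in \N,
\end{equation}
which depends smoothly on $v$.

\subsection{The polar compactification}

The pair $[k_1,k_2] \in (\K \times \K)/\M$ and the number $e^{-r} \in (0,1)$ are coordinates on $\G \setminus \K$. Adding the value $e^{-r} = 0$ gives a compact manifold with boundary $\overline\G$. This is a classical compactification, and $\overline\X = \overline\G/\K$. We verify the properties that we need.

\begin{lemma} \label{Lem-Comp}
Left and right translations extend to a smooth action of $\G \times \G$ on $\overline\G$. The map $\Xi(v,y,y') = a_{-\log y} \, v \, a_{\log y'}$ extends to a smooth map
$$\Xi: \big( \N \times [0,\infty)^2 \big) \setminus \{(e,0,0)\} \to \overline\G,$$
which is invariant under the dilations $(v,y,y') \mapsto (\delta_tv,ty,ty')$.
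\end{lemma}

\dem For the first claim it suffices to show that invariant vector fields extend smoothly to $\overline\G$ and are tangent to the boundary. By symmetry we consider left-invariant ones. Since $\Ad(k_2)$ is smooth, we only need to differentiate $k_1a_r\exp(sY)k_2$ for $Y$ in a basis of $\mathfrak g$. If $Y \in \mathfrak k$ we get a derivative in $k_2$. If $Y$ generates $\{a_r\}$ we get $\partial_r$. The remaining vectors are $Y = Z - \vartheta Z$, with $Z \in \mathfrak g_\beta$, $\beta>0$ and $\vartheta$ the Cartan involution. For $Y' = Z+\vartheta Z \in \mathfrak k$ we have
$$Y = \coth(\beta r) \, Y' - \frac{1}{\sinh(\beta r)} \Ad(a_{-r})Y'.$$
This gives derivatives in $k_2$ and $k_1$ whose coefficients are smooth in $e^{-r}$.

The curves $a_{-\log y}$ and $a_{\log y'} = wa_{-\log y'}w^{-1}$ are smooth in $\overline\G$ up to the parameter $0$. So $\Xi$ is smooth where $y>0$ or $y'>0$. When $v \neq e$, \eqref{Eq-Bruhat} gives
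$$\Xi(v,y,y') = \big( a_{-\log y} \overline v a_{\log y} \big) \, ua_s \, a_{-\log(yy')} \, \big( \delta_{y'}v' \big) w^{-1}.$$
Both factors in parentheses are polynomial in $y,y'$ in exponential coordinates, so $\Xi$ is smooth there too. Invariance under dilations is immediate. \fin

In Iwasawa coordinates $P = va_{\log y}k$ and $Q = v'a_{\log y'}k'$, we have
\begin{equation} \label{Eq-Iwasawa}
P^{-1}Q = k^{-1} \, \Xi(v^{-1}v',y,y') \, k'.
\end{equation}
As radial variable we use
$$L(g) = \frac1\kappa \log \|\Ad_g\|_2,$$
where the Hilbert-Schmidt norm comes from the Cartan inner product. This function is smooth, $\K$-biinvariant, symmetric and subadditive, and $L \ge L(e)>0$. It has positive derivative in $r>0$, and $L-r$ is a smooth function of $e^{-r} \in [0,1]$. If $v_{\beta\beta'}: \mathfrak g_{\beta'} \to \mathfrak g_\beta$ are the blocks of $\Ad_v$, then
\begin{equation} \label{Eq-Gauge}
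e^{L \circ \Xi} = \frac{\rho^2}{yy'}, \qquad \rho(v,y,y')^{4\kappa} = \sum_{\beta \ge \beta'} y^{2(\kappa-\beta)} (y')^{2(\kappa+\beta')} \|v_{\beta\beta'}\|_2^2.
\end{equation}
The function $\rho$ is homogeneous of degree $1$. The terms $\beta = \beta' = \pm\kappa$ give $\rho \ge \max(y,y')$, and \eqref{Eq-Bruhat} shows that $v_{\kappa,-\kappa} \neq 0$ for $v \neq e$. Thus $\rho$ is positive and smooth away from $(e,0,0)$, and $\{\rho \le 2\}$ is compact.

\subsection{Herz-Schur estimates}

The first estimate below is a quantitative form of weak amenability. Its proof follows the pattern of the factorizations known for trees and hyperbolic graphs, see \cite{Oz}. Set $\nu = [\frac n2]+1$.

\begin{lemma} \label{Lem-HS}
Let $f$ be a smooth function supported in a fixed compact interval, $t>0$ and $u \in C^\nu(\overline\G)$. Then
$$\|f(L/t)\|_\Sc \lesssim \|f\|_{C^{\nu+2}} \qquad \mbox{and} \qquad \|u f(L/t)\|_\Sc \lesssim (1+t) \|u\|_{C^\nu} \|f\|_{C^{\nu+2}}.$$
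\end{lemma}

\dem Let $F$ be a $C^\nu$ function on $\K^2 \times \N \times [0,\infty)^2$ supported in $\{\rho \le 2\}$. For $s>0$ define
$$F_s(P,Q) = F \big( k,k',\delta_{1/s}(v^{-1}v'),y/s,y'/s \big).$$
We claim that $\|F_s\|_\Sc \lesssim \|F\|_{C^\nu}$. Translating $P$ and $Q$ by $a_{-\log s}$, we may take $s = 1$. Consider the Sobolev space of order $\nu$ on $\K \times \N \times [0,\infty)$, defined by $\partial_{y'}$ and the left-invariant vector fields of $\K \times \N$. The functions $F_1(P,\cdot)$ have norm $\lesssim \|F\|_{C^\nu}$ in it. Point evaluations are uniformly bounded on it, since the dimension is $n<2\nu$. This is the required factorization. Also, $F_s$ vanishes unless $y,y' \le 2s$. Hence for $0<\mathrm{Re}\,z \le 1$ inequality \eqref{Eq-Sum} gives
\begin{equation} \label{Eq-Mellin}
\Big\| \int_0^\infty (y/s)^z (y'/s)^z F_s(P,Q) \, \frac{ds}s \Big\|_\Sc \lesssim \frac{\|F\|_{C^\nu}}{\mathrm{Re}\,z}.
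\end{equation}

Take $\theta \in C_c^\infty(1,2)$ with $\int \theta(s) \frac{ds}s = 1$ and let $F = \theta(\rho)\rho^{-2z}u(k^{-1}\Xi k')$. By \eqref{Eq-Iwasawa} and \eqref{Eq-Gauge}, the integral in \eqref{Eq-Mellin} equals $(ue^{-zL})(P^{-1}Q)$. Therefore
$$\|ue^{-zL}\|_\Sc \lesssim \frac{(1+|z|)^\nu}{\mathrm{Re}\,z} \|u\|_{C^\nu}.$$
When $u = 1$ there is a better choice. Set $\Theta(\rho) = \int_\rho^\infty \theta(s)\frac{ds}s$, which equals $1$ near $\rho = 0$, and
$$F = 2z\Theta(\rho) + c_z\theta(\rho)\rho^{-2z} \qquad \mbox{with} \qquad c_z = \int \theta(s)(1-s^{2z}) \frac{ds}s = O(|z|).$$
Integration by parts gives $2z\int \Theta(s)s^{2z}\frac{ds}s = 1-c_z$. So the integral in \eqref{Eq-Mellin} is now $e^{-zL(P^{-1}Q)}$, and
$$\|e^{-zL}\|_\Sc \lesssim \frac{|z|(1+|z|)^\nu}{\mathrm{Re}\,z}.$$
Fourier inversion for $e^sf(s)$ gives $f(s) = \int c(\xi)e^{-(1+i\xi)s}d\xi$, with $\int |c(\xi)|(1+|\xi|)^{\nu+1}d\xi \lesssim \|f\|_{C^{\nu+2}}$. For $t \ge 1$ we conclude by taking $z = (1+i\xi)/t$. For small $t$ we have $f(L/t) = 0$, and the remaining $t \le 1$ reduce to $t = 1$ by rescaling $f$. \fin

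\subsection{Boundary multipliers} \

\noindent {\bf Proof of Theorem B i).} The space $\X$ is hyperbolic and has bounded geometry, and Lemma \ref{Lem-HS} gives \eqref{Eq-W}. Both \eqref{Eq-W} and \eqref{Eq-Reg} pass to closed subgroups. So it suffices to prove \eqref{Eq-Reg} on $\G$ with $\varepsilon = 1$ and $A_D \lesssim_D \|u\|_{C^\mu}$, where $\mu = [\frac12\dim\X]+1$. By translation, we may take $c = o$.

Let $\omega^\pm \in \overline\X$ be the limits of $a_{\pm r}o$ as $r \to \infty$. The map $(v,y) \mapsto va_{\log y}o$ is a diffeomorphism from $\N \times [0,\infty)$ onto $\overline\X \setminus \{\omega^+\}$. Indeed, it is smooth by Lemma \ref{Lem-Comp}. By the Iwasawa and Bruhat decompositions it is a diffeomorphism on the interior and on the boundary, and the curves $v = \mathrm{const}$ are transverse to the boundary. In these coordinates $\omega^- = (e,0)$ and $a_{-r}$ acts as $(v,y) \mapsto (\delta_{e^{-r}}v,e^{-r}y)$.

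Write $P = ka_rk'$. We shall find $\alpha(P)$ and functions $f_P$ on $\overline\X$ such that
$$e^r \big( u(P^{-1}Qo) - \alpha(P) \big) = f_P(Qo) \ \mbox{ for } Q \in V, \qquad \|f_P\|_{C^\mu} \lesssim_D \|u\|_{C^\mu}.$$
Point evaluations are uniformly bounded on the Sobolev space $H^\mu(\overline\X)$, so this gives \eqref{Eq-Reg}. If $r \le D+1$, take $\alpha(P) = 0$ and $f_P = e^ru(P^{-1}\cdot)$. If $r>D+1$, consider the following neighborhood of $\omega^+$:
$$\mathcal O = \big\{ k_1a_so : \ D+1<s \le \infty, \ d(k_1a_{D+1}o,a_{D+1}o)<1 \big\}.$$
Each $x \in \mathcal O \cap \X$ has $(a_ro|x)_o>D$. Hence $k^{-1}Qo \notin \mathcal O$ for $Q \in V$. Fix $\theta \in C^\infty(\overline\X)$ equal to $1$ outside $\mathcal O$ and to $0$ near $\omega^+$. Take $\alpha(P) = u(k'^{-1}\omega^-)$ and
$$f_P(kx) = e^r\theta(x) \big( u(k'^{-1}a_{-r}x) - \alpha(P) \big).$$
On the support of $\theta$, the map $a_{-r}$ converges to the constant $\omega^-$ at rate $e^{-r}$, together with all its derivatives. This gives the bound for $f_P$. \fin

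\section{\bf Littlewood-Paley theory for length functions} \label{S4}

A group with property (T) has no unbounded conditionally negative length, so Markov semigroups are of no help in the radial variable. We argue instead by induction on $p$, in the spirit of Pisier and Xu \cite{PX}. We use randomized paraproducts as in \cite{MR}.

\begin{theorem} \label{Thm-Radial}
Let $\G$ be unimodular and let $L: \G \to (0,\infty)$ be continuous, proper, symmetric and subadditive. Assume that $\sup_{t>0}\|f(L/t)\|_\Sc \lesssim \|f\|_{C^{J_0}}$ for smooth $f$ supported in any fixed compact interval. Then, for $1<p<\infty$,
$$\|\phi(L)\|_{\Mp} \le C_p \max_{j \le J_0+5} \, \sup_{t>0} |t^j\phi^{(j)}(t)|.$$
\end{theorem}

\dem We call \emph{window} a function $f \in C_c^\infty(0,\infty)$, and write $f_k$ for the multiplier with symbol $f(L/2^k)$, $k \in \Z$. Constants may depend on the exponents and on the supports of the windows. Interpolating between $L_2$ and $L_\infty$,
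\begin{equation} \label{Eq-Diag}
\Big( \sum_k \|f_kx\|_q^q \Big)^{1/q} \lesssim \|f\|_{C^{J_0}}\|x\|_q \qquad (2 \le q \le \infty).
\end{equation}
Denote the norms $\|(\sum x_k^*x_k)^{1/2}\|_q$ and $\|(\sum x_kx_k^*)^{1/2}\|_q$ by $C_q$ and $R_q$, and their maximum by $RC_q$.

Fix a real window $\psi$ supported in $[\frac12,2]$ with $\sum_k\psi(t/2^k)^2 = 1$. Put $\psi^\xi(t) = e^{i\xi t}\psi(t)$ and $J_1 = J_0+3$. We shall prove, for every even integer $p$, that
\begin{equation} \label{Eq-Sp}
\Big\| \sum_k\varepsilon_k\psi_k^\xi x \Big\|_p \lesssim (1+|\xi|)^{J_1}\|x\|_p \qquad (|\varepsilon_k| \le 1, \ \xi \in \R).
\end{equation}
This implies the theorem. Indeed, write $\psi(t)\phi(2^kt) = \int c_k(\xi)e^{i\xi t}d\xi$. Under the hypothesis on $\phi$ we have $\sup_k|c_k(\xi)| \lesssim (1+|\xi|)^{-J_1-2}$. Since $T_{\phi(L)} = \int\sum_kc_k(\xi)\psi_k^\xi d\xi$, interpolation and duality finish the proof. The same expansion gives, for every window $f$,
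\begin{equation} \label{Eq-Expand}
f_k = \sum_{|j| \le C}\int c_j(\xi)\psi_{k+j}^\xi \, d\xi, \qquad \int|c_j(\xi)|(1+|\xi|)^{J_1}d\xi \lesssim \|f\|_{C^{J_1+1}}.
\end{equation}
Inequality \eqref{Eq-Sp} is clear for $p = 2$. We assume it for $p$ and prove it for $q = p+2$.

\noindent \textbf{1) Consequences of the induction hypothesis.} Let $2 \le r \le p$, let $f$ be a fixed window and let $\varepsilon_k$ be independent random signs. By \eqref{Eq-Sp}, \eqref{Eq-Expand} and interpolation, the operators $\sum_j\varepsilon_jf_j$ are uniformly completely bounded on $L_r$. Since $\sum_kf_kx_k = \mathbb E(\sum_j\varepsilon_jf_j)(\sum_k\varepsilon_kx_k)$, the noncommutative Khintchine inequality gives
\begin{equation} \label{Eq-Synth}
\Big\| \sum_kf_kx_k \Big\|_r \lesssim \mathbb E \Big\| \sum_k\varepsilon_kx_k \Big\|_r \lesssim \|(x_k)\|_{RC_r}.
\end{equation}
Applying the first inequality to $e_{k1} \otimes x_k$ and to $e_{1k} \otimes x_k$ shows that
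\begin{equation} \label{Eq-Col}
(x_k) \mapsto (f_kx_k) \ \mbox{ is bounded on $C_r$ and on $R_r$.}
\end{equation}
Now fix $x \in \mathcal A$ with $\|x\|_q = 1$ and set
$$A = \sup_{\xi \in \R} \, (1+|\xi|)^{-J_1} \big\| (\psi_k^\xi x)_k \big\|_{RC_q}.$$
This is finite, since only finitely many $k$ contribute. It does not change when $x$ is replaced by $x^*$. By \eqref{Eq-Expand}, every window satisfies
\begin{equation} \label{Eq-A}
\|(f_kx)\|_{RC_q} + \|(f_kx^*)\|_{RC_q} \lesssim A\|f\|_{C^{J_1+1}}.
\end{equation}
Our goal is to show that $A \lesssim 1$.

\noindent \textbf{2) A bilinear estimate.} Let $b \in C_c^\infty((0,\infty)^2)$, let $c$ be a fixed window and let $l \in \Z$. Let $B_k$ be the bilinear multiplier with symbol
$$b \big( L(g)/2^k,L(h)/2^k \big) \, c \big( L(gh)/2^{k-l} \big).$$
We claim that
\begin{equation} \label{Eq-Bil}
\Big\| \sum_kB_k(x^*,x) \Big\|_{q/2} \lesssim (1+A)\|b\|_{C^{2J_1}},
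\end{equation}
and that there is an additional factor $2^{-\theta l}$, with $\theta = \theta(q)>0$, when $l \ge 0$ and $b$ vanishes on the diagonal.

Normalize $\|b\|_{C^{2J_1}} = 1$. Choose a window $f$ with $f \otimes f = 1$ on the support of $b$ and put $f^\alpha(s) = e^{i\alpha s}f(s)$. Then $b = \iint\widehat b(\alpha,\beta)f^\alpha \otimes f^\beta \, d\alpha \, d\beta$, and
$$B_k(y,z) = \iint\widehat b(\alpha,\beta) \, c_{k-l} \big( f_k^\alpha y \cdot f_k^\beta z \big) \, d\alpha \, d\beta, \qquad \iint|\widehat b| \, (1+|\alpha|+|\beta|)^{J_0+J_1+1} \lesssim 1.$$
By \eqref{Eq-Diag} and H\"older's inequality, $B = (B_k)_k$ is bounded as a map
\begin{equation} \label{Eq-Square}
B: L_{q_1} \times L_{q_2} \to \ell_r(L_r), \qquad 2 \le q_1,q_2 \le \infty, \quad \frac1r = \frac1{q_1}+\frac1{q_2}.
\end{equation}
Suppose that $b$ vanishes on the diagonal. Then
$$b(s,t) = \iint\widehat b(\alpha,\beta)f^{\alpha+\beta}(s)f(t) \big( e^{i\beta(t-s)}-1 \big) \, d\alpha \, d\beta.$$
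We apply Lemma \ref{Lem-L1} to the pair $(f_k^{\alpha+\beta}y,f_kz)$ and the kernel
$$\big( e^{i\beta(L(R)-L(P))/2^k}-1 \big) \, c \big( L(P^{-1}R)/2^{k-l} \big).$$
On its support $|L(R)-L(P)| \le C2^{k-l}$. Take $\omega \in C_c^\infty(\R)$ equal to $1$ on $[-C,C]$. We may replace the first factor by $F((L(R)-L(P))/2^{k-l})$, where $F(s) = (e^{i\beta2^{-l}s}-1)\omega(s)$. Its Schur norm is $\lesssim \|\widehat F\|_1 \lesssim 2^{-l}|\beta|$. By Plancherel and Cauchy-Schwarz, \eqref{Eq-Square} therefore holds for $q_1 = q_2 = 2$ with norm $\lesssim 2^{-l}$. By bilinear interpolation, it holds with norm $\lesssim 2^{-\theta'l}$, for some $\theta'>0$, whenever $q_1$ and $q_2$ are finite.

Next, consider the linear map $y \mapsto B(y,x)$. By the above, it is bounded
$$L_{q_1} \to \ell_2(L_2) = C_2 \quad \mbox{for} \quad \frac1{q_1} = \frac12-\frac1q,$$
with the additional factor when $b$ vanishes on the diagonal. On the other hand, a column $(y_kz_k)$ is the product of the diagonal matrix $(y_k)$ and the column $(z_k)$. So \eqref{Eq-Col}, \eqref{Eq-Diag} and \eqref{Eq-A} show that the same map is bounded
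$$L_{q_1} \to C_p \quad \mbox{for} \quad \frac1{q_1} = \frac1p-\frac1q,$$
with norm $\lesssim A$. If $p = 2$, the first bound is already a bound $L_q \to C_{q/2}$. If $p>2$, then $2<q/2<p$ and we interpolate between the two. In both cases $\|B(x^*,x)\|_{C_{q/2}} \lesssim 1+A$, with the additional factor when it applies. The row norm is estimated in the same way, freezing the first argument. Finally, $B_k = \widetilde c_{k-l}B_k$ for a window $\widetilde c$ equal to $1$ on the support of $c$. So \eqref{Eq-Synth} gives the claim.

\noindent \textbf{3) The square function.} Let $\varphi$ be a window equal to $1$ on $[\frac14,4]$ and supported in $[\frac18,8]$. Define
$$\mathcal K_\xi(s,t) = \sum_k\psi^{-\xi}(s/2^k)\psi^\xi(t/2^k), \qquad \mathcal H(s,u) = \sum_k\psi(s/2^k)^2\varphi(u/2^k),$$
and $\mathcal E(s,t,u) = 1-\mathcal K_\xi(s,t)-\mathcal H(s,u)-\mathcal H(t,u)$. We evaluate these functions at $(s,t,u) = (L(g),L(h),L(gh))$, where each variable is at most the sum of the other two. We have
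$$\sum_k|\psi_k^\xi x|^2 = x^*x - \sum_k\varphi_k \big( \psi_k^2x^* \cdot x \big) - \sum_k\varphi_k \big( x^* \cdot \psi_k^2x \big) - B_{\mathcal E}(x^*,x).$$
By the first inequality in \eqref{Eq-Synth}, the first sum on the right has $L_{q/2}$-norm $\lesssim \mathbb E\|\sum_k\varepsilon_k\psi_k^2x^*\|_q\|x\|_q \lesssim A$. The second sum is similar.

Now $\mathcal H(s,u) = 1$ for $u/s \in [\frac12,2]$, and $\mathcal H(s,u) = 0$ for $u/s \notin [\frac1{16},16]$. Also $\mathcal K_\xi(s,t) = 0$ for $s/t \notin [\frac14,4]$. It follows that $\mathcal E$ vanishes when $t \le s/32$ or $s \le t/32$. Take a window $\chi$ equal to $1$ on $[\frac1{64},64]$ and supported in $[\frac1{128},128]$. Then
$$\mathcal E = \sum_{l \ge -7}\sum_k\mathcal E(s,t,u) \, \psi(s/2^k)^2\chi(t/2^k)\psi(u/2^{k-l})^2.$$
For $l \ge 13$ both $\mathcal H$-terms vanish. The inner sum is then of the form considered in Step 2, with $c = \psi^2$ and $b(s,t) = (1-\mathcal K_\xi(s,t))\psi(s)^2\chi(t)$. This $b$ vanishes on the diagonal. For each of the remaining values of $l$, the inner sum is a finite sum of symbols of that form, with windows $c$ independent of $\xi$. In all cases $\|b\|_{C^{2J_1}} \lesssim (1+|\xi|)^{2J_1}$. Summing \eqref{Eq-Bil} over $l$, we arrive at
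$$\big\| (\psi_k^\xi x) \big\|_{C_q}^2 \lesssim (1+|\xi|)^{2J_1}(1+A).$$
The same inequality for $x^*$ controls the row norm. Hence $A^2 \lesssim 1+A$ and $A \lesssim 1$.

\noindent \textbf{4) Conclusion.} Let $d_k = \varepsilon_k\psi_k^\xi x$, with $k$ in a fixed residue class modulo $q+2$. Take $q$ distinct such indices. The values of $L$ on the Fourier support of the term with the largest index exceed the sum of its values on the other supports. By subadditivity, $\tau(d_{k_1}^*d_{k_2} \cdots d_{k_{q-1}}^*d_{k_q}) = 0$. Pisier's inequality for $q$-orthogonal sums \cite{Pi} states that, for even $q$, this condition implies $\|\sum_kd_k\|_q \lesssim \|(d_k)\|_{RC_q}$. Adding over the residue classes proves \eqref{Eq-Sp} for $q$. \fin

\section{\bf The rank one theorem} \label{S5}

\noindent {\bf Proof of Theorem A.} Let $\eta$ be a smooth function of $r(g)$, equal to $0$ for $r \le \frac54$ and to $1$ for $r \ge \frac74$. Let $\widetilde\eta$ be another one, equal to $0$ for $r \le 1$ and to $1$ for $r \ge \frac54$. Decompose
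$$m = (1-\eta)m + \eta m^\flat + \eta(m-m^\flat).$$
We use a standard fact on eigenfunction expansions over compact Riemannian manifolds. The $C^\nu$-norms of the normalized eigenfunctions and their counting function grow polynomially, while the coefficients of a function decay at any prescribed polynomial rate when it has enough derivatives. This fixes $J$, independently of $p$. Note also that Mikhlin conditions in $r \ge 1$ and in $L$ are equivalent.

\noindent \textbf{1) The local part.} The local theorem \cite[Theorem A]{CGPT2} states that a symbol supported in a fixed compact set satisfies $\|\cdot\|_{\Mp} \lesssim \sum_{|\gamma| \le \nu}\|L_{\mathrm R}^{|\gamma|}d^\gamma(\cdot)\|_\infty$. By the Leibniz rule, $\|(1-\eta)m\|_{\Mp} \lesssim \|m\|_{\mathrm{loc}}$.

\noindent \textbf{2) The averaged part.} The value $m^\flat(k_1a_rk_2)$ depends only on $r$, $k_1\M$ and $k_2^{-1}w\M$. The last two are the directions of $go$ and $g^{-1}o$. Let $(e_i)$ be an orthonormal basis of eigenfunctions on $\K/\M$, and define $u_i \in C^\infty(\overline\X)$ by $u_i(ka_ro) = \widetilde\eta(r)e_i(k\M)$. Expanding in both directions,
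$$(\eta m^\flat)(g) = \sum_{i,j}u_i(go) \, u_j(g^{-1}o) \, \phi_{ij}(L(g)),$$
where, for $J$ large enough,
$$\sum_{i,j}\|u_i\|_{C^\nu}\|u_j\|_{C^\nu} \max_{l \le \nu+7}\sup_{t>0}|t^l\phi_{ij}^{(l)}(t)| \lesssim \|m\|_{J,0}.$$
The first two factors are bounded multipliers by Theorem B i) and \eqref{Eq-Dual}. The third is bounded by Theorem \ref{Thm-Radial}, which applies with $J_0 = \nu+2$ by Lemma \ref{Lem-HS}. Hence $\|\eta m^\flat\|_{\Mp} \lesssim \|m\|_{J,0}$.

\noindent \textbf{3) The remainder.} Let $m_k = \eta(m-m^\flat)\psi(L/2^k)^2$, which vanishes for $k$ below some constant. Expand in eigenfunctions on $(\K \times \K)/\M$, extended to functions $u_i \in C^\infty(\overline\G)$ by means of $\widetilde\eta$. We obtain $m_k = \sum_iu_if_{ik}(L/2^k)$, where the $f_{ik}$ are supported in $[\frac12,2]$ and
$$\sum_i\|u_i\|_{C^\nu}\|f_{ik}\|_{C^{\nu+2}} \lesssim 2^{-k\sigma}\|m-m^\flat\|_{J,\sigma}.$$
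Lemma \ref{Lem-HS} and \eqref{Eq-Interp} give $\|m_k\|_{\Mp} \lesssim 2^{k(|1-2/p|-\sigma)}\|m-m^\flat\|_{J,\sigma}$. This is summable, and the inequality in Theorem A follows.

\noindent \textbf{4) Optimality for $SL_2(\R)$.} Here $a_r = \mathrm{diag}(e^{r/2},e^{-r/2})$ and $\M = \{\pm1\}$. Put
$$\zeta(g) = \frac12 \big( g_{11}+g_{22}+i(g_{12}-g_{21}) \big).$$
This function restricts to a character of $\K$, and $\zeta(k_1a_rk_2) = \zeta(k_1)\zeta(k_2)\cosh(r/2)$. Let $0 \le \sigma<|1-\frac2p|$ and $m = L^{-\sigma}\zeta/|\zeta|$. Then $m^\flat = 0$ and the right hand side in Theorem A is finite. We show that $T_m$ is unbounded on $L_p(\V)$. The argument works equally for $\overline m$, so by duality we may assume $p>2$. It exploits the double zero of the spherical Plancherel density, as \cite{BF} does for free groups.

Fix a nonzero window $f \ge 0$ supported in $[1,2]$. For large $t$, define $x$ by $\widehat x = L^\sigma f(L/t)/\zeta$. The radial Haar density is $\sinh r$, so $\|x\|_2 \approx t^{\sigma+1/2}$. In Iwasawa coordinates, with $\N = \R$, the Haar measure is $y^{-2}dv \, dy \, dk$ and
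$$\frac1{\zeta(P^{-1}Q)} = \zeta(k)\overline{\zeta(k')} \, \frac{2\sqrt{yy'}}{y+y'+i(v'-v)}.$$
Multiplication by $y^{-1/2}$ changes the measure into $dv \, d(\log y) \, dk$ and removes the factor $\sqrt{yy'}$. Convolution by $(y+y'+iv)^{-1}$ has norm $2\pi$ on $L_2(\R)$. Hence this kernel defines an operator of norm $\lesssim t$ on any slab where $\log y$ ranges over an interval of length $O(t)$. The kernel of $x$ is block tridiagonal with respect to such slabs. It is obtained from the kernel above by a Schur multiplier of norm $\lesssim t^\sigma$, according to Lemma \ref{Lem-HS}. Therefore $\|x\|_\infty \lesssim t^{\sigma+1}$ and
$$\|x\|_p \lesssim t^{\sigma+1-1/p}.$$
On the other hand, $T_mx$ has the $\K$-biinvariant coefficients $f(L/t)/\cosh(r/2)$. The spherical Plancherel theorem \cite{He} gives
$$\|T_mx\|_p^p = C\int_0^\infty \Big| \int_0^\infty\frac{f(L/t)}{\cosh(r/2)}\varphi_\xi(r)\sinh r \, dr \Big|^p \xi\tanh(\pi\xi) \, d\xi,$$
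where the spherical functions are given by Mehler's formula
$$\varphi_\xi(r) = \frac{\sqrt2}\pi\int_0^r\frac{\cos(\xi s)}{\sqrt{\cosh r-\cosh s}} \, ds.$$
We have $\varphi_\xi(r) \gtrsim re^{-r/2}$ when $\xi r \le 1$. So the inner integral is $\gtrsim t^2$ for $\xi \le 1/(3t)$, and $\|T_mx\|_p \gtrsim t^{2-3/p}$. Thus $\|T_m\| \gtrsim t^{1-2/p-\sigma}$, which tends to infinity. \fin

\begin{remark}
\emph{We do not know the optimal value of $J$, nor whether the endpoint $\sigma = |1-2/p|$ is admissible. We have only shown that decay of $m-m^\flat$ is necessary for $SL_2(\R)$. It would be interesting to decide for which other groups with nontrivial $\M$ it is needed.}
\end{remark}

\section*{\bf Appendix -- Stratified Lie groups}

The obstruction found in \cite{CGPT2} comes from lifting the symbol to the Lie algebra in order to apply the Euclidean theorem of \cite{CGPT1}. We stay in the group and use martingales of block diagonal matrices, as was done for trees in \cite{GPPW}. Let $d(P,Q) = L_{\mathrm{SR}}(P^{-1}Q)$, let $\delta_t$ be the dilations and set $\nu = [\frac n2]+1$. We need three known results.
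\begin{itemize}
\item[a)] Since $\G$ is amenable, $\|m\|_{\Mp}$ is the cb-norm of the Schur multiplier $m(P^{-1}Q)$ on $S_p(L_2(\G))$ \cite{CS}. For a continuous kernel, this cb-norm is the supremum of the cb-norms over finite subsets of $\G$ \cite[Theorem 1.19]{LdlS}.
\item[b)] Since $d$ is doubling, there are $b>1$ and finitely many sequences $(\mathcal D_k^\alpha)_{k \in \Z}$ of nested partitions of $\G$ with the following properties \cite{HK}. The members of $\mathcal D_k^\alpha$ have diameter $\lesssim b^k$. Every ball of radius $b^k$ lies in a member of $\mathcal D_k^\alpha$ for some $\alpha$.
\item[c)] For noncommutative martingales, $[\mathrm{BMO},L_2]_{2/p} \subset L_p$ with norm $O(p)$ for $2 \le p<\infty$ \cite{Mu,JM}. The BMO norm is the maximum of the column norm $\sup_i\|\mathbb E_i\sum_{k \ge i}|d_k|^2\|_\infty^{1/2}$ and its row analogue.
\end{itemize}

\noindent {\bf Proof of Theorem C.} Normalize the sum in the statement to be $1$. By \eqref{Eq-Dual} we may assume $p \ge 2$. Choose $\varphi \in C_c^\infty(\{0<L_{\mathrm{SR}}<\frac12\})$ with $\sum_k\varphi \circ \delta_{b^{-k}} = 1$ away from $e$, and put $m_k = m \cdot (\varphi \circ \delta_{b^{-k}})$. By homogeneity of the hypothesis, the functions $m_k \circ \delta_{b^k}$ are bounded in $C^\nu$ and supported in a fixed compact set. It suffices to bound the finite sums of the $m_k$ uniformly.

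Take a smooth partition of unity on $\G$ subordinate to balls of radius $\frac12$, with bounded overlap and uniformly bounded left-invariant derivatives. Dilate it by $b^k$. Group its members according to an index $\alpha$ given by b) for the concentric ball of radius $b^k$. This gives functions $\theta_{k\alpha}$ with $\sum_\alpha\theta_{k\alpha} = 1$. Fix $\alpha$, drop it from the notation and set
$$M_k(P,Q) = \theta_k(P) \, m_k(P^{-1}Q).$$
There is an integer $c$ such that $M_k(P,Q) \neq 0$ only if $P,Q$ lie in the same member of $\mathcal D_k$ and in different members of $\mathcal D_{k-c}$. We may restrict $k$ to a finite subset of a residue class modulo $c$.

After dilating both variables by $b^k$, the functions $M_k(P,\cdot)$ and $M_k(\cdot,Q)$ are bounded in the Sobolev space $H^\nu(\G)$ defined by left-invariant vector fields. Since $\nu \ge \frac{n+1}2$, point evaluations on this space are bounded and $\frac14$-H\"older continuous for $d$. Hence, for $E \in \mathcal D_i$, $Q_0 \in E$ and $k \ge i$,
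\begin{equation} \tag{A.1} \label{Eq-Freeze}
\big\| M_k(P,Q)-M_k(P,Q_0) \big\|_{\Sc(\G \times E)} \lesssim b^{(i-k)/4},
\end{equation}
and likewise with the roles of $P$ and $Q$ interchanged.

By a) we may work with matrices $x$ indexed by a finite subset of $\G$, with entries in $M_d$. Let $\mathbb E_k$ be the conditional expectation onto the matrices which are block diagonal with respect to $\mathcal D_k$. These form an increasing filtration. If $S_k$ is the Schur multiplier with symbol $M_k$, then $S_kx = (\mathbb E_k-\mathbb E_{k-c})S_kx$ is a martingale difference. The column BMO norm of $\sum_kS_kx$ is therefore the supremum, over $i$ and $E \in \mathcal D_i$, of the operator norm of the column $(S_k(x)\1_E)_{k \ge i}$. By \eqref{Eq-Freeze},
$$S_k(x)\1_E = D_kx\1_E + O \big( b^{(i-k)/4}\|x\|_\infty \big),$$
where $D_k$ is multiplication by $M_k(\cdot,Q_0)$. These functions are bounded and their supports have bounded overlap, so $\sum_k|D_k|^2 \lesssim 1$. The column thus has norm $\lesssim \|x\|_\infty$. The row norm is estimated in the same way. Since $\sum_kM_k$ is a bounded function, $\sum_kS_k$ is also bounded on $S_2$. By c), its norm on $S_p$ is $O(p)$, uniformly in $d$ and in the finite set. Adding over $\alpha$ and the residue classes completes the proof. \fin

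\end{document}
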